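\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bw}{{\bf w}}
\newcommand{\bx}{{\bf x}}
\newcommand{\be}{{\bf e}}
\newcommand{\bT}{{\bf T}}
\newcommand{\bW}{{\bf W}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bU}{{\bf U}}
\newcommand{\bV}{{\bf V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\def\div{\operatorname{div}}
\def\curl{\operatorname{curl}}

\begin{document}

\title{On finite time blow-up of coupled Navier-Stokes systems\\ with local conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $m$ copies of the unforced incompressible Navier-Stokes equations in $\R^3$, coupled through constant coefficients in the convective term so that energy and momentum are conserved locally. The class contains the Navier-Stokes equations ($m=1$) and magnetohydrodynamics ($m=2$). Tao proved blow-up for a nonlocal model with the Navier-Stokes scaling and energy identity, and it has remained open whether a system of differential equations can behave in the same way. We show that it can. Treating the coefficients of the nonlinearity as unknowns, we construct a system with $m=18$ that blows up in a self-similar way from smooth compactly supported data. When the divergence constraint is dropped, an explicit system of three fields in EMAC form does the same. We also prove blow-up in every dimension $n\ge5$ for the model of Plech\'a\v{c} and \v{S}ver\'ak, for which they gave numerical evidence.
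\end{abstract}

\section{Introduction}

The systems considered here govern $m$ vector fields $\bu=(\bu_1,\dots,\bu_m)$ on $\R^3$. For $t>0$ and $i=1,\dots,m$, they read
\begin{eqnarray}
\partial_t\bu_i+\sum_{j,k}\Gamma_{ijk}(\bu_j\cdot\nabla)\bu_k+\nabla p_i-\nu\Delta\bu_i&=&{\bf 0},\label{ns1}\\
\div\bu_i&=&0,\label{ns2}
\end{eqnarray}
where the $p_i$ are pressures, $\nu>0$ is the viscosity, and the real constants $\Gamma_{ijk}$ satisfy
\begin{equation}\label{sym}
\Gamma_{ijk}=\Gamma_{kji}.
\end{equation}
The choice $m=1$, $\Gamma_{111}=1$ gives the Navier-Stokes equations (NSE). The choice $m=2$, $\Gamma_{111}=\Gamma_{212}=1$, $\Gamma_{122}=\Gamma_{221}=-1$, with the other entries zero, gives magnetohydrodynamics (MHD) with equal diffusivities. Coupled copies of this kind go back to Kraichnan \cite{Kr61}. Every such system has the scaling, the rotational symmetry and the pressure structure of the NSE. By \eqref{sym}, it also has a local energy balance.

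Our purpose is to decide whether these properties rule out singularities. For a number of model equations, blow-up is known but there is no coercive energy identity \cite{MS01,GP09,LS08}. Dyadic models \cite{KP05,Ch08} keep the energy identity and give up physical space. The strongest earlier result in this direction that we know is due to Tao \cite{Tao16}, who proved blow-up for an averaged three-dimensional NSE with the usual energy identity. His nonlinearity is built from Fourier multipliers, rotations and dilations. It therefore leaves untouched the methods that use the local nature of the equations, such as the local energy inequality \cite{CKN82} and backward uniqueness \cite{ESS03}. A local model with an energy identity was proposed by Plech\'a\v{c} and \v{S}ver\'ak \cite{PS03}. They proved that its radial solutions with compactly supported data stay regular in dimensions $n\le4$, and they found numerical evidence of blow-up for $n>4$. Constructions in which an external force takes part in the blow-up, from \cite{Sch85} to recent ones such as \cite{GG26}, address a different question. To our knowledge, it has been open whether {\it an unforced system of differential equations in $\R^3$, with a quadratic nonlinearity and with the scaling and energy identity of the NSE, can blow up from smooth finite energy data}.

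We show that it can, and that this happens within the class \eqref{ns1}--\eqref{sym}. The construction has a parallel in the work of Charnyi, Heister, Olshanskii and Rebholz \cite{CHOR17} on Galerkin methods. They regard the form of the nonlinear term as an unknown, allow gradients to move into the pressure, and impose conservation laws as linear conditions on the coefficients. The outcome is the energy, momentum and angular momentum conserving (EMAC) form, whose balance laws do not depend on the divergence constraint. We extend this form to $m$ fields and impose one more linear condition on its coefficients, namely that a prescribed singular field be a solution. For suitable rational fields this is a finite linear system, and its solvability comes down to balance conditions for the energy. Fitting an equation to a given singular solution is a familiar device, used for instance in \cite{Tao16b}. There the nonlinearity may be any smooth function, whereas here it has to be quadratic with constant coefficients. We obtain blow-up for \eqref{ns1}--\eqref{sym} with $m=18$, and for the EMAC system without constraint with $m=3$. The EMAC form also leads to a short proof of the blow-up predicted in \cite{PS03}. We prove nothing about the NSE or MHD themselves.

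The paper is organized as follows. Section 2 collects vector identities, the coupled EMAC form, and two facts from linear algebra. Section 3 states and proves the blow-up results. Section 4 gives the explicit system with three fields, and Section 5 summarizes.

\section{Notation and preliminaries}

We write $\|\cdot\|_q$ for the $L^q(\R^3)$ norm, $\be_a$ for the unit vectors, and $\epsilon_{abc}$ for the permutation symbol. Repeated indices $b,c$ are summed. We set
\[
\rho=|\bx|^2,\qquad s=1-t,
\]
and for functions of $(\rho,s)$ a prime denotes $\partial/\partial\rho$.

A {\it triple} is a family $\bU=(\bU^1,\bU^2,\bU^3)$ of vector fields. For two triples, define the triple
\[
[\bU,\bV]^a=\epsilon_{abc}(\bU^b\cdot\nabla)\bV^c.
\]
The following triples are invariant under simultaneous rotations of space and of the index $a$, like the hedgehog fields of gauge theory. For a scalar function $h(\rho,s)$, let
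\begin{align*}
\bT^a&=\be_a\times\bx,&\bW^a(h)&=\tfrac12\curl(h\bT^a)=(h+\rho h')\be_a-h'x_a\bx,\\
\bZ^a&=\rho\be_a-3x_a\bx,&\bG^a(h)&=\nabla(hx_a)=h\be_a+2h'x_a\bx.
\end{align*}
The fields $g\bT^a$ and $\bW^a(h)$ are divergence-free, and $\bW(h)=h'\bZ+\bG(h)$. With
\[
Lg:=\nu(4\rho g''+10g')+\partial_sg,
\]
we have
\begin{equation}\label{heat}
(\nu\Delta-\partial_t)(g\bx)=(Lg)\bx,\quad(\nu\Delta-\partial_t)(g\bT)=(Lg)\bT,\quad(\nu\Delta-\partial_t)\bW(h)=(Lh)'\bZ+\bG(Lh).
\end{equation}

For any vector $\bv$,
\begin{align*}
(\bv\cdot\nabla)(g\bT^c)&=2g'(\bv\cdot\bx)\bT^c+g\,\be_c\times\bv,\\
(\bv\cdot\nabla)\bW^c(h)&=2(\bv\cdot\bx)\big((2h'+\rho h'')\be_c-h''x_c\bx\big)-h'(v_c\bx+x_c\bv).
\end{align*}
We also have $\bT^b\cdot\bx=0$, $\bW^b(h)\cdot\bx=hx_b$, and the contractions
\begin{gather*}
\epsilon_{abc}x_b\be_c=\bT^a,\qquad\epsilon_{abc}x_b\bT^c=x_a\bx-\rho\be_a,\qquad\epsilon_{abc}\,\be_c\times\be_b=-2\be_a,\\
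\epsilon_{abc}(\bT^b)_c=-2x_a,\qquad\epsilon_{abc}\,\be_c\times\bT^b=-\bT^a.
\end{gather*}
Combining these formulas gives
\begin{align}
[\tilde g\bT,g\bT]&=-\tilde gg\,\bT,\label{id1}\\
[\bW(\tilde h),\bW(h)]&=(2\rho\tilde hh''+5\tilde hh'+\rho\tilde h'h')\,\bT,\label{id2}\\
[g\bT,\bW(h)]&=-gh'\,\bZ,\label{id3}\\
[\bW(h),g\bT]^a&=(2hg'-h'g)(x_a\bx-\rho\be_a)-2g(h+\rho h')\be_a\nonumber\\
&=-(2hg'+h'g)\,\bZ^a-2\bG^a(hg).\label{id4}
\end{align}

\subsection{A parameterized EMAC nonlinearity}

The EMAC form of \cite{CHOR17} is $(\nabla\bu+(\nabla\bu)^T)\bu+(\div\bu)\bu=\div(\bu\otimes\bu+\frac12|\bu|^2I)$. For $m$ fields and coefficients satisfying \eqref{sym}, we define
\begin{equation}\label{emac}
NL_i(\bu)=\sum_{j,k}\Gamma_{ijk}\big((\bu_j\cdot\nabla)\bu_k+(\div\bu_j)\bu_k\big)+\frac12\sum_{j,k}\Gamma_{jik}\nabla(\bu_j\cdot\bu_k).
\end{equation}
This is a divergence, so each field has a local momentum balance. We write $NL(\bu)=\div F(\bu,\bu)$ with $F$ symmetric and bilinear. Next, multiply \eqref{emac} by $\bu_i$ and sum over $i$. By \eqref{sym}, the first and the last term each contribute $\frac12\sum\Gamma_{ijk}\,\bu_j\cdot\nabla(\bu_i\cdot\bu_k)$. Hence
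\begin{equation}\label{flux}
\sum_i\bu_i\cdot NL_i(\bu)=\div\sum_{i,j,k}\Gamma_{ijk}(\bu_i\cdot\bu_k)\bu_j,
\end{equation}
whether or not the fields are divergence-free.

Under \eqref{ns2}, the expression \eqref{emac} differs from the nonlinearity in \eqref{ns1} by a gradient. Smooth solutions of \eqref{ns1}--\eqref{sym} thus satisfy
\begin{equation}\label{lei}
\partial_t\frac{|\bu|^2}2+\div\Big(\frac12\sum_{i,j,k}\Gamma_{ijk}(\bu_i\cdot\bu_k)\bu_j+\sum_ip_i\bu_i\Big)+\nu|\nabla\bu|^2=\nu\Delta\frac{|\bu|^2}2.
\end{equation}
Since \eqref{flux} needs no constraint, we may also drop the constraint and the pressure altogether:
\begin{equation}\label{free}
\partial_t\bu_i+NL_i(\bu)-\nu\Delta\bu_i={\bf 0}.
\end{equation}
This is a viscous system of conservation laws with a quadratic flux and the strictly convex entropy $\frac12|\bu|^2$. Smooth decaying solutions of either system satisfy $\frac12\frac d{dt}\|\bu\|_2^2+\nu\|\nabla\bu\|_2^2=0$.

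\subsection{Functions of the similarity variable}

Set
\[
R=\rho+s,\qquad\sigma=s/R,\qquad\cP^w_N=\operatorname{span}\{\sigma^jR^{-w}:0\le j\le N\}.
\]
Then $\rho=(1-\sigma)R$. With $\mu=w+j$, differentiation of $s^jR^{-\mu}$ gives
\begin{align}
(\sigma^jR^{-w})'&=-\mu\,\sigma^jR^{-w-1},\label{der}\\
L(\sigma^jR^{-w})&=\big(j\sigma^{j-1}+\mu(\nu(4\mu-6)-1)\sigma^j-4\nu\mu(\mu+1)\sigma^{j+1}\big)R^{-w-1}.\label{Lform}
\end{align}
So $\partial_\rho$ maps $\cP^w_N$ into $\cP^{w+1}_N$, multiplication by $\rho$ maps it into $\cP^{w-1}_{N+1}$, and $L$ maps it into $\cP^{w+1}_{N+1}$. For $\nu=\frac1{20}$ we record
\begin{equation}\label{Lval}
\begin{gathered}
R^2L\frac1R=-\frac{11}{10}-\frac25\sigma,\qquad R^2L\frac\sigma R=1-\frac95\sigma-\frac65\sigma^2,\qquad R^2L\frac{\sigma^2}R=2\sigma-\frac{21}{10}\sigma^2-\frac{12}5\sigma^3,\\
R^{3/2}LR^{-1/2}=-\frac35-\frac3{20}\sigma.
\end{gathered}
\end{equation}

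Define a linear functional $I$ on $\cP^3_6$ by $I(\sigma^jR^{-3})=I_j$, where $I_0=1$ and $I_{j+1}=\frac{2j+1}{2j+6}I_j$. Thus
\begin{equation}\label{Ival}
(I_1,\dots,I_5)=\Big(\frac16,\frac1{16},\frac1{32},\frac7{384},\frac3{256}\Big).
\end{equation}
Up to a positive factor, $I(e)$ is the integral of $\rho\,e$ over $\R^3$ at $s=1$.

\begin{Lemma}\label{lem1}
If $e\in\cP^3_6$ and $I(e)=0$, then $e+2\rho f'+5f=0$ for some $f\in\cP^3_5$. The coefficients of $\sigma^0R^{-3}$ in $e$ and $f$ are equal.
\end{Lemma}

\begin{proof}
By \eqref{der}, the operator $-2\rho\partial_\rho-5$ sends $\sigma^jR^{-3}$ to $((2j+1)\sigma^j-(2j+6)\sigma^{j+1})R^{-3}$. For $j=0,\dots,5$ these are six independent elements of $\ker I$, which has dimension six. The last claim can be read off from the same formula.
\end{proof}

\begin{Lemma}\label{lem2}
Let $g\in(\cP^1_2)^3$ and $z\in(\cP^w_2)^3$ each have linearly independent components. If $r\in(\cP^{w+1}_4)^3$ and $r\cdot z=0$, then $r=(Eg)\times z$ for a constant $3\times3$ matrix $E$.
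\end{Lemma}

\begin{proof}
Remove the powers of $R$, so that all components are polynomials in $\sigma$. Those of $z$ form a basis of the quadratics. Hence $r\mapsto r\cdot z$ maps triples of quartics onto the polynomials of degree at most six, and its kernel has dimension $15-7=8$.

The map $y\mapsto y\times z$ sends the nine-dimensional space of triples of quadratics into this kernel. If $y\times z=0$, then $y=\phi(\sigma)z$. Some linear combination of the components of $z$ equals $1$ and another equals $\sigma^2$, so $\phi$ is a polynomial of degree zero. The image therefore has dimension $8$, and $r=y\times z$ for some $y$. Finally, $y=Eg$ because the components of $g$ also form a basis.
\end{proof}

\section{Blow-up with and without the constraint $\div\bu_i=0$}

We call $\bu$ a {\it smooth solution} on $[0,T)$ if it is continuous in time with values in $H^k$ for every $k$. Such solutions exist locally and are unique, by the same arguments as for the NSE. Our main result is the following.

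\begin{Proposition}\label{main}
Consider either
\begin{enumerate}
\item[(a)] the incompressible system \eqref{ns1}--\eqref{ns2} with $m=18$, or
\item[(b)] the system \eqref{free} with $m=3$.
\end{enumerate}
There are constants $\Gamma_{ijk}$ satisfying \eqref{sym} with the following property. For every $\nu>0$ there is an initial value in $C_c^\infty(\R^3)^{3m}$, divergence-free in case (a), whose solution is smooth on $[0,1)$ and satisfies
\begin{equation}\label{asym}
\big\|\sqrt{1-t}\;\bu(t,\sqrt{1-t}\;\cdot\,)-\Phi\big\|_6\le C(1-t)^\delta
\end{equation}
for some $\delta>0$ and some smooth nonzero $\Phi\in L^6$. In particular, $(1-t)^{1/4}\|\bu(t)\|_6\to\|\Phi\|_6>0$, and the solution blows up at $t=1$.
\end{Proposition}

The substitution $\bu\mapsto c\,\bu(t,\bx/c)$ multiplies $\nu$ by $c^2$ and leaves $\Gamma$ unchanged. We may therefore fix $\nu=\frac1{20}$. Section \ref{s31} constructs an exact self-similar solution, and Section \ref{s32} removes its slowly decaying tail.

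\subsection{Self-similar solutions}\label{s31}

\begin{Proposition}\label{ss}
In each of the cases (a) and (b), there are constants satisfying \eqref{sym} for which the system has a nonzero classical solution
\[
\bu^*(t,\bx)=s^{-1/2}\Phi(\bx/\sqrt s),\qquad t<1.
\]
It satisfies $|\partial_t^l\nabla^j\bu^*|\le C_{j,l}R^{-(1+j+2l)/2}$ for all $j,l\ge0$, and in case (a) $|\nabla p^*|\le CR^{-3/2}$.
\end{Proposition}

Case (b) is verified in Section \ref{s4}. The proof of case (a) occupies the next four subsections.

\subsubsection{Radial equations}

Group the 18 fields into six triples $\bU_1,\bU_2,\bU_3,\bV_1,\bV_2,\bV_3$. With repeated Greek indices summed from 1 to 3, consider the system
\begin{align}
\partial_t\bU_\gamma+M_{\gamma\beta\delta}[\bU_\beta,\bU_\delta]-\lambda_{\alpha\beta\gamma}[\bV_\beta,\bV_\alpha]+\nabla p_\gamma&=\nu\Delta\bU_\gamma,\label{sysU}\\
\partial_t\bV_\alpha+N_{\alpha\beta\delta}[\bU_\beta,\bV_\delta]+\lambda_{\alpha\beta\gamma}[\bV_\beta,\bU_\gamma]+\nabla q_\alpha&=\nu\Delta\bV_\alpha,\label{sysV}
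\end{align}
where $p_\gamma$ and $q_\alpha$ are triples of pressures. The array $\lambda$ is arbitrary, while $M$ and $N$ are antisymmetric in their first and third indices. Since $\epsilon_{abc}=-\epsilon_{cba}$, every coefficient is unchanged when the field being evolved is exchanged with the field being differentiated. So \eqref{sysU}--\eqref{sysV} has the form \eqref{ns1}, and \eqref{sym} holds.

We look for a solution
\begin{equation}\label{ansatz}
\bU_\gamma=g_\gamma\bT,\qquad\bV_\alpha=\bW(h_\alpha),\qquad g\in(\cP^1_2)^3,\quad h\in(\cP^{1/2}_2)^3.
\end{equation}
Regard $\lambda$ as a trilinear form on $\R^3$, and move the gradients in \eqref{heat} and \eqref{id4} into the pressure by setting
\begin{equation}\label{pres}
p_\gamma=0,\qquad q_\alpha^a=x_a\big(Lh_\alpha+2\lambda_{\alpha\beta\gamma}h_\beta g_\gamma\big).
\end{equation}
By \eqref{heat}--\eqref{id4}, equations \eqref{sysU}--\eqref{sysV} then hold provided that
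\begin{equation}\label{red}
(r_U)_\gamma=-M_{\gamma\beta\delta}\,g_\beta g_\delta,\qquad(r_V)_\alpha=-N_{\alpha\beta\delta}\,g_\beta h'_\delta,
\end{equation}
where
\begin{align*}
r_U&:=Lg+\lambda(2\rho h''+5h',h,\cdot)+\rho\lambda(h',h',\cdot)\in(\cP^2_5)^3,\\
r_V&:=(Lh)'+2\lambda(\cdot,h,g')+\lambda(\cdot,h',g)\in(\cP^{5/2}_4)^3.
\end{align*}
Once $g$ and $h$ are fixed, \eqref{red} is linear in $(\lambda,M,N)$. By the antisymmetry of $M$ and $N$, it requires $g\cdot r_U=0$ and $h'\cdot r_V=0$. These two quantities are related by
\begin{equation}\label{bal}
g\cdot r_U+\rho\,h'\cdot r_V=e+2\rho f'+5f,\qquad e:=g\cdot Lg+\rho\,h'\cdot(Lh)',\quad f:=\lambda(h',h,g),
\end{equation}
which follows from the product rule and is the radial form of the energy balance.

\subsubsection{Choice of the profile}

With constants $A,B>0$, take
\[
g=R^{-1}\big(1+\tfrac{11}{10}\sigma,\ A\sigma,\ B\sigma^2\big),\qquad h=R^{-1/2}\big(1+\tfrac35\sigma,\ \sigma,\ \sigma^2\big).
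\]
Each of $g$, $h$ and $h'$ has linearly independent components. By \eqref{Lform} and \eqref{Lval}, the functions $Lg_1$ and $Lh_1$ have no $\sigma^0$ term, and by \eqref{der} neither does $(Lh_1)'$. The second and third components of $g$ and $h'$ contain the factor $\sigma$. Therefore
\begin{equation}\label{al}
h'\cdot(Lh)'=R^{-4}\sum_{l=1}^5a_l\sigma^l
\end{equation}
for some numbers $a_l$, and $e\in\cP^3_6$ has no $\sigma^0$ term.

From \eqref{Lval} and \eqref{Ival},
\[
I\Big(\frac\sigma RL\frac\sigma R\Big)=\frac16-\frac9{80}-\frac3{80}=\frac1{60},\qquad I\Big(\frac{\sigma^2}RL\frac{\sigma^2}R\Big)=\frac1{16}-\frac{49}{1280}-\frac9{320}=-\frac1{256}.
\]
It follows that $I(e)=c_0+A^2/60-B^2/256$, with $c_0$ independent of $A$ and $B$. We fix $A,B>0$ so that $I(e)=0$. Lemma \ref{lem1} then provides numbers $f_1,\dots,f_5$ such that the right-hand side of \eqref{bal} vanishes whenever
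\begin{equation}\label{fl}
\lambda(h',h,g)=R^{-3}\sum_{l=1}^5f_l\sigma^l.
\end{equation}

\subsubsection{Energy flux}

We now choose $\lambda$. Write
\[
h=R^{-1/2}\sum_{j=0}^2H_j\sigma^j,\qquad h'=R^{-3/2}\sum_{j=0}^2K_j\sigma^j,\qquad g=R^{-1}\sum_{j=0}^2G_j\sigma^j,
\]
where $K_j=-(j+\frac12)H_j$. Each of the three families of coefficients is a basis of $\R^3$, so the numbers $\ell_{ijk}=\lambda(K_i,H_j,G_k)$ can be prescribed freely. By \eqref{der},
\[
\lambda(h',h,g)=R^{-3}\sum\ell_{ijk}\sigma^{i+j+k},\qquad2\lambda(h',h,g')+\lambda(h',h',g)=-R^{-4}\sum\big(j+2k+\tfrac52\big)\ell_{ijk}\sigma^{i+j+k}.
\]
Let $\ell_{ijk}=0$ except for the following indices.
\begin{center}
\begin{tabular}{c|c|c|c|c|c}
$l=i+j+k$&1&2&3&4&5\\ \hline
$(i,j,k)$&$(1,0,0)$&$(2,0,0)$&$(2,1,0)$&$(2,1,1)$&$(2,1,2)$\\
&$(0,1,0)$&$(1,1,0)$&$(1,2,0)$&$(1,2,1)$&$(1,2,2)$
\end{tabular}
\end{center}
In each column the two values of $j+2k$ differ by one. For each $l=1,\dots,5$ we can thus solve the $2\times2$ system
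\[
\sum_{i+j+k=l}\ell_{ijk}=f_l,\qquad\sum_{i+j+k=l}\big(j+2k+\tfrac52\big)\ell_{ijk}=a_l.
\]
The second equations and \eqref{al} give $h'\cdot r_V=0$. The first equations give \eqref{fl}, and then \eqref{bal} gives $g\cdot r_U=0$.

\subsubsection{The remaining coefficients}

The $\sigma^5$ coefficient of $r_U$ is a multiple of $\lambda(K_2,H_2,\cdot)$. It vanishes because no index $(2,2,k)$ appears in the table. Hence $r_U\in(\cP^2_4)^3$, and Lemma \ref{lem2} applies to both $r_U$ and $r_V$. It gives constant matrices $E$ and $\tilde E$ with
\[
r_U=(Eg)\times g,\qquad r_V=(\tilde Eg)\times h'.
\]
This is \eqref{red} with $M_{\gamma\beta\delta}=-\epsilon_{\gamma\kappa\delta}E_{\kappa\beta}$ and $N_{\alpha\beta\delta}=-\epsilon_{\alpha\kappa\delta}\tilde E_{\kappa\beta}$, and these arrays have the required antisymmetry.

The fields \eqref{ansatz} are divergence-free and smooth wherever $R>0$ and $s\ge0$. Under $(\bx,s)\mapsto(c\bx,c^2s)$ they are homogeneous of degree $-1$, and the pressures \eqref{pres} are homogeneous of degree $-2$. This gives the self-similar form and the bounds in Proposition \ref{ss}(a). \qed

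\subsection{Compactly supported data}\label{s32}

The profile $\Phi$ decays only like $|\bx|^{-1}$, so it has infinite energy. We prove Proposition \ref{main} by showing that $\bu^*$ is stable up to finitely many directions, and that those directions can be corrected with compactly supported fields. The strategy is a known one; see \cite{CRS19} for the nonlinear heat equation.

In case (a), let $X$ be the divergence-free subspace of $L^6(\R^3)^{3m}$, and let $\mathbb P$ be the Leray projection applied to each field. In case (b), let $X=L^6(\R^3)^{3m}$ and let $\mathbb P$ be the identity. The smooth compactly supported elements of $X$ form a dense subspace $X_c$, and $\Phi\in X$.

The operator $e^{\nu t\Delta}\mathbb P\div$ is convolution with a kernel satisfying $|\mathcal K_t(\bx)|\le C(\sqrt t+|\bx|)^{-4}$ (the Oseen estimate, see \cite{LR02}). Hence
\begin{equation}\label{oseen}
\|\mathcal K_t\|_1\le Ct^{-1/2},\qquad\|\mathcal K_t\|_{6/5}\le Ct^{-3/4}.
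\end{equation}
By the second bound and Young's inequality,
\[
\mathcal B(\bv,\bw)(t)=\int_0^t\mathcal K_{t-\tau}*F(\bv,\bw)(\tau)\,d\tau
\]
is a bounded bilinear map on $Y=C([0,\frac34];X)$. A {\it mild solution} is a solution of $\bu=e^{\nu t\Delta}\bu(0)-\mathcal B(\bu,\bu)$ that is continuous with values in $X$. Mild solutions are unique, again by \eqref{oseen}. The bounds in Proposition \ref{ss} and Duhamel's formula show that $\bu^*$ is one.

\subsubsection{The rescaled solution map}

The field $\bu^*+\bw$ is a mild solution on $[0,\frac34]$ with initial value $\Phi+\phi$ if and only if
\begin{equation}\label{pert}
\bw+2\mathcal B(\bu^*,\bw)+\mathcal B(\bw,\bw)=e^{\nu t\Delta}\phi.
\end{equation}
On this interval $\bu^*$ is bounded. In the equivalent norm $\sup_te^{-\Lambda t}\|\bw(t)\|_6$ on $Y$, the operator $2\mathcal B(\bu^*,\cdot)$ has norm $O(\Lambda^{-1/2})$ by \eqref{oseen}. So the linear part of \eqref{pert} is invertible. The inverse function theorem gives a solution $\bw[\phi]\in Y$ that depends smoothly on small $\phi\in X$, with $\|\bw[\phi]\|_Y\le C\|\phi\|_6$. Define
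\[
S(\phi)(\bx)=\tfrac12\,\bw[\phi]\big(\tfrac34,\tfrac\bx2\big).
\]
Since $\bu^*(\frac34,\bx)=2\Phi(2\bx)$, the solution at time $\frac34$ equals $2(\Phi+S(\phi))(2\bx)$.

Let $\mathcal L=S'(0)$. Then $\mathcal L\phi$ is obtained by applying the dilation $\bv\mapsto\frac12\bv(\cdot/2)$, whose norm on $X$ is $2^{-1/2}$, to
\begin{equation}\label{lin}
e^{3\nu\Delta/4}\phi-2\int_0^{3/4}\mathcal K_{3/4-\tau}*F(\bu^*,\bw)(\tau)\,d\tau,
\end{equation}
where $\bw$ solves the linearization of \eqref{pert}.

The integral in \eqref{lin} is a compact operator of $\phi$. Indeed, for fixed $\tau<\frac34$, the map $\bv\mapsto\mathcal K_{3/4-\tau}*F(\bu^*(\tau),\bv)$ is a multiplication by a continuous function vanishing at infinity, followed by a convolution with an $L^1$ kernel. It is a norm limit of integral operators with smooth compactly supported kernels, so it is compact on $L^6$. If $\phi\rightharpoonup0$ along a sequence, the integrand thus tends to zero in norm for each $\tau$. The integral then tends to zero by \eqref{oseen} and dominated convergence. As $X$ is reflexive, compactness follows.

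Consequently $\mathcal L$ is the sum of a compact operator and an operator of norm at most $2^{-1/2}$. Its spectrum in $\{|z|>2^{-1/2}\}$ consists of isolated eigenvalues of finite algebraic multiplicity. Fix $\vartheta\in(2^{-1/2},1)$ such that the circle $|z|=\vartheta$ contains no spectrum. Let $P_+$ be the spectral projection for $|z|>\vartheta$, which is real and has finite rank, and let $P_-=1-P_+$. For some $\vartheta_-<\vartheta<\vartheta_+$ and all $j\ge0$,
\begin{equation}\label{dich}
\|\mathcal L^jP_-\|\le C\vartheta_-^j,\qquad\|\mathcal L^{-j}P_+\|\le C\vartheta_+^{-j},
\end{equation}
where the inverse is taken on $P_+X$.

\subsubsection{Correction of the unstable directions}

Since $X_c$ is dense, $P_+X_c=P_+X$. Choose a subspace $X_0\subset X_c$ that $P_+$ maps bijectively onto $P_+X$. Let $\mathcal Z$ be the space of sequences $(\phi_j)_{j\ge0}$ in $X$ with finite norm $\sup_j\vartheta^{-j}\|\phi_j\|_6$. The map
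\[
\mathcal G\big((\phi_j),\chi\big)=\big(\phi_0-\chi,\ (\phi_{j+1}-S(\phi_j))_{j\ge0}\big)
\]
from $\mathcal Z\times X_0$ to $X\times\mathcal Z$ is $C^1$ near the origin, because $S$ is smooth and $S(0)=0$.

Its derivative at the origin is invertible. To see this, let $(\zeta,(\eta_j))\in X\times\mathcal Z$. By \eqref{dich}, the equations $\phi_0-\chi=\zeta$ and $\phi_{j+1}-\mathcal L\phi_j=\eta_j$ have exactly one solution in $\mathcal Z\times X_0$, given in turn by
\[
P_+\phi_j=-\sum_{l\ge j}\mathcal L^{j-l-1}P_+\eta_l,\qquad P_+\chi=P_+(\phi_0-\zeta),\qquad P_-\phi_j=\mathcal L^jP_-(\zeta+\chi)+\sum_{l<j}\mathcal L^{j-l-1}P_-\eta_l.
\]
So $\mathcal G=(\zeta,0)$ has a small solution for every small $\zeta\in X$. Take $\zeta=\psi-\Phi$ with $\psi\in X_c$ close to $\Phi$. We obtain a sequence with
\begin{equation}\label{orbit}
\phi_{j+1}=S(\phi_j),\qquad\|\phi_j\|_6\le C\vartheta^j,\qquad\Phi+\phi_0=\psi+\chi\in X_c.
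\end{equation}

\subsubsection{The singular solution}

Let $t_j=1-4^{-j}$, and for $t_j\le t\le t_{j+1}$ set
\[
\bu(t,\bx)=\bu^*(t,\bx)+2^j\,\bw[\phi_j]\big(4^j(t-t_j),2^j\bx\big).
\]
Each piece is a rescaled mild solution, and the pieces match by \eqref{orbit}. Hence $\bu$ is a mild solution on $[0,1)$ with initial value $\psi+\chi\in X_c$. On $[t_j,t_{j+1}]$ we have $\|\bu(t)-\bu^*(t)\|_6\le C2^{j/2}\vartheta^j$. This is \eqref{asym} with $4^{-\delta}=\vartheta$.

It remains to check that $\bu$ is smooth. By uniqueness, it coincides with the local smooth solution while that solution exists. The smooth solution can be continued as long as $\|\nabla\bu\|_2$ stays bounded. Testing with $-\Delta\bu$ and using $|NL(\bu)|\le C|\bu||\nabla\bu|$ gives the usual estimate
\[
\frac d{dt}\|\nabla\bu\|_2^2+\nu\|\Delta\bu\|_2^2\le C\|\bu\|_6^4\|\nabla\bu\|_2^2.
\]
Since $\|\bu\|_6$ is bounded on compact subsets of $[0,1)$, the solution is smooth on $[0,1)$. This proves Proposition \ref{main}. \qed

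\subsection{A single field in dimension five and higher}

The model of Plech\'a\v{c} and \v{S}ver\'ak \cite{PS03} for one vector field on $\R^n$ is
\begin{equation}\label{ps}
\partial_t\bu+a(\bu\cdot\nabla)\bu+\frac{1-a}2\nabla|\bu|^2+\frac12(\div\bu)\bu=\Delta\bu+\kappa\nabla\div\bu,
\end{equation}
with constants $a$ and $\kappa\ge0$. For $a=\frac12$, its nonlinearity is one half of the EMAC form.

\begin{Proposition}\label{psprop}
Let $n\ge5$, $a\in\R$ and $\kappa\ge0$. There are radial initial data in $C_c^\infty(\R^n)^n$ for which the smooth solution of \eqref{ps} exists only for a finite time.
\end{Proposition}

By the regularity theorem of \cite{PS03}, the condition $n\ge5$ cannot be weakened for radial data.

\begin{proof}
By uniqueness, the solution stays radial, so $\bu=-y(t,r)\,\bx/r$ with $r=|\bx|$. Its gradient is symmetric, and the nonlinearity equals one half of the EMAC form for every $a$. The momentum balance becomes
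\[
y_t=\frac34(y^2)_r+\frac{n-1}{2r}y^2+(1+\kappa)\Big(y_{rr}+\frac{n-1}ry_r-\frac{n-1}{r^2}y\Big).
\]
We test it with a positive weight, in the manner of Kaplan \cite{Ka63}. Let $\omega=r^{5/2}e^{-r}$ and $J=\int_0^\infty y\,\omega\,dr$. The functions $y$ and $y_r$ are bounded and $y=O(r)$ at the origin, so integration by parts leaves no boundary terms. It gives
\[
\frac{dJ}{dt}=\int_0^\infty(y^2\omega_1+y\,\omega_2)\,dr,\qquad\omega_1=\frac{n-1}{2r}\omega-\frac34\omega_r=\Big(\frac{4n-19}{8r}+\frac34\Big)\omega,
\]
where $|\omega_2|\le C(1+r^{-2})\omega$. For $n\ge5$ we have $\omega_1\ge\frac18(1+r^{-1})\omega$. Thus $\omega_2^2/\omega_1\le C(r^{-1/2}+r^{5/2})e^{-r}$, and both $\omega_2^2/\omega_1$ and $\omega^2/\omega_1$ are integrable. The inequalities of Young and Cauchy-Schwarz yield
\[
\frac{dJ}{dt}\ge\frac12\int_0^\infty y^2\omega_1\,dr-\frac12\int_0^\infty\frac{\omega_2^2}{\omega_1}\,dr\ge c_1J^2-c_2,
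\]
with $c_1,c_2>0$ depending only on $n$ and $\kappa$. Choose data with $J(0)>\sqrt{c_2/c_1}$. Then $J$ cannot stay finite for all $t>0$.
\end{proof}

\subsection{Discussion}

The dimension in Proposition \ref{main} is the lowest possible. In $\R^2$, the energy identity bounds $\bu$ in $L^4$ of space-time, and Ladyzhenskaya's argument gives global smooth solutions for every $m$ and every $\Gamma$ satisfying \eqref{sym}.

For the NSE, a self-similar solution with profile in $L^6$ must vanish, by Tsai's extension \cite{Ts98} of the theorem of Ne\v{c}as, R\r{u}\v{z}i\v{c}ka and \v{S}ver\'ak \cite{NRS96}. Their proofs use a maximum principle for the Bernoulli function. Proposition \ref{ss} shows that some such special structure is indispensable. The exclusion of Leray's self-similar singularities does not follow from scaling, incompressibility, the transport form of the nonlinearity and the balance \eqref{lei} alone. By Proposition \ref{main}, these properties do not imply global regularity either.

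We make no claim that $m=18$ is minimal, or that the blow-up occurs for an open set of data.

\section{An Explicit Example}\label{s4}

We now prove Proposition \ref{ss}(b) by writing down the coefficients. Any three quadratic forms $Q_i(z)=\sum_{j,k}\Gamma_{jik}z_jz_k$ on $\R^3$ determine an array $\Gamma$ satisfying \eqref{sym}. Put $\Theta(z)=z\cdot Q(z)$, so that $\partial_i\Theta=2P_i+Q_i$ with $P_i(z)=\sum_{j,k}\Gamma_{ijk}z_jz_k$. For radial fields $\bu_i=v_i(\rho,s)\bx$, formula \eqref{emac} gives
\begin{equation}\label{rad}
NL_i(\bu)=\big((2\rho\partial_\rho+4)P_i(v)+(\rho\partial_\rho+1)Q_i(v)\big)\bx=\big((\rho\partial_\rho+2)\,\partial_i\Theta(v)-Q_i(v)\big)\bx.
\end{equation}
Take $v=R^{-1}(1,\sigma,\sigma^2)$, that is,
\[
\bu_i=\frac{(1-t)^{i-1}\,\bx}{(|\bx|^2+1-t)^i},\qquad i=1,2,3,
\]
and
\begin{align*}
Q_1&=11z_1^2+840z_1z_2-1960z_2^2-700z_2z_3,\\
Q_2&=-1225z_1^2+1785z_1z_2-680z_2^2+5180z_1z_3-5856z_2z_3-3840z_3^2,\\
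Q_3&=-4480z_1z_2+5472z_2^2+3840z_2z_3.
\end{align*}
Then $\Theta=11z_1^3-385z_1^2z_2-175z_1z_2^2-680z_2^3-384z_2^2z_3$. The two ingredients of \eqref{rad} are listed below.
\begin{center}
\begin{tabular}{c|l|l}
$i$&$R^2\,\partial_i\Theta(v)$&$R^2\,Q_i(v)$\\ \hline
1&$33-770\sigma-175\sigma^2$&$11+840\sigma-1960\sigma^2-700\sigma^3$\\
2&$-385-350\sigma-2040\sigma^2-768\sigma^3$&$-1225+1785\sigma+4500\sigma^2-5856\sigma^3-3840\sigma^4$\\
3&$-384\sigma^2$&$-4480\sigma+5472\sigma^2+3840\sigma^3$
\end{tabular}
\end{center}
By \eqref{der}, the operator $\rho\partial_\rho+2$ sends $\sigma^jR^{-2}$ to $((j+2)\sigma^{j+1}-j\sigma^j)R^{-2}$. Hence $NL_i(\bu)$ equals $R^{-2}\bx$ times
\[
-11-4\sigma,\qquad1225-2205\sigma-1470\sigma^2,\qquad4480\sigma-4704\sigma^2-5376\sigma^3
\]
for $i=1,2,3$, respectively. Comparison with \eqref{heat} and \eqref{Lval} shows that
\[
NL_i(\bu)=d_i\,\big(\tfrac1{20}\Delta-\partial_t\big)\bu_i,\qquad(d_1,d_2,d_3)=(10,1225,2240).
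\]
So the fields $\bu_i^*=\sqrt{d_i}\,\bu_i$ solve \eqref{free} with $\nu=\frac1{20}$ and with the coefficients $\Gamma_{ijk}/\sqrt{d_id_jd_k}$, which still satisfy \eqref{sym}. The self-similar form and the bounds follow from homogeneity. \qed

\section{Conclusions and Future Directions}

Choosing the coefficients of a conservative nonlinearity by linear algebra has produced unforced three-dimensional systems that blow up from smooth compactly supported data. They are systems of differential equations, and they have the scaling and the local energy balance of the NSE. The table compares them with earlier models.
\begin{center}
\small
\begin{tabular}{l|c|c|c|c|l}
model&dimension&energy identity&differential&div.-free&blow-up\\ \hline
complex NSE&3&&\textbf{+}&\textbf{+}&\cite{LS08}\\
averaged NSE&3&\textbf{+}&&\textbf{+}&\cite{Tao16}\\
\eqref{ps}&$\ge5$&\textbf{+}&\textbf{+}&&Proposition \ref{psprop}\\
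\eqref{free}, $m=3$&3&\textbf{+}&\textbf{+}&&Proposition \ref{main}(b)\\
\eqref{ns1}--\eqref{sym}, $m=18$&3&\textbf{+}&\textbf{+}&\textbf{+}&Proposition \ref{main}(a)
\end{tabular}
\end{center}

Two questions are left open. The first is how small $m$ can be. The second concerns angular momentum, the third invariant of the EMAC form. It is conserved for each field when $\Gamma$ is symmetric in all three indices, because the flux in \eqref{emac} is then a symmetric tensor. Our construction provides only the symmetry \eqref{sym}, and we do not know whether a fully symmetric coupling can blow up in three dimensions.

\end{document}
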